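\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\msh}{\mathscr H}
\newcommand{\bB}{\mathbf B}
\newcommand{\bw}{\mathbf w}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
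\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Density bounds for RDEs with drift]{Two-sided density bounds and Varadhan estimates for rough differential equations with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider rough differential equations with drift, driven by a fractional Brownian motion with Hurst parameter $H>\frac14$, under the uniform parabolic H\"ormander condition. We prove matching upper and lower bounds for the density at all pairs of points. They are expressed through one deterministic control problem, and they appear to be new even for diffusions. It follows that the small noise decay of the density is governed, up to a constant factor, by the energy of non-degenerate controls. For $H=\frac12$ we identify the limit exactly, with no assumption on the controls. This closes the gap between the two estimates of Ben Arous and L\'eandre.
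\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $H\in(\frac14,1)$, and let $B$ be an $\R^d$-valued fractional Brownian motion whose independent components have variance $t^{2H}$ at time $t$. This paper is about the law of the solution of the rough differential equation
\begin{equation}\label{sde}
X^\eps_t=x+\int_0^tV_0(X^\eps_s)\,ds+\eps\sum_{i=1}^d\int_0^tV_i(X^\eps_s)\,dB^i_s,\qquad \eps,t\in(0,1].
\end{equation}
The vector fields $V_0,\dots,V_d$ on $\R^n$ are bounded together with all their derivatives. For $H=\frac12$, \eqref{sde} is a Stratonovich equation.

For a word $J=(j_1,\dots,j_m)$ in the letters $0,\dots,d$, put $V_{[J]}=[\cdots[V_{j_1},V_{j_2}],\dots,V_{j_m}]$. Let $\cA(l)$ be the set of words of length $1\le m\le l$ with $j_1\ne0$. The following condition is assumed in the whole paper. It allows brackets with the drift.

\begin{hypothesis}\label{hyp}
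There are $l\ge1$ and $c_0>0$ such that
\[
\sum_{J\in\cA(l)}\langle V_{[J]}(z),\zeta\rangle^2\ge c_0|\zeta|^2,\qquad z,\zeta\in\R^n.
\]
\end{hypothesis}

Then $X_t^\eps$ has a smooth density $p^\eps_t(x,\cdot)$, see \cite{KS2,BH,CHLT}, and one would like to know its size. For $H=\frac12$ and $V_0=0$, the answer is the two-sided Gaussian bound of Jerison and S\'anchez-Calle \cite{JS} and Kusuoka and Stroock \cite{KS3}. A general drift changes the picture. The density may vanish on open sets, and Ben Arous and L\'eandre \cite{BL} found that it may be exponentially small on the diagonal. As far as we know, matching bounds with a non-horizontal drift are available only for special families: Kolmogorov operators and chains \cite{Po,DM}, the models of \cite{CMP}, and the operators attached to Asian options \cite{CPR}.

For $H\ne\frac12$, the sharp hypoelliptic bounds known to us concern $V_0=0$. Geng, Ouyang and Tindel \cite{GOT} proved the lower bound near the diagonal. Baudoin, Feng and Ouyang \cite{BFO} proved a Gaussian upper bound on Carnot groups, and Geng and Wang \cite{GW} a local upper bound for joint densities. Tail estimates are studied in \cite{BNOT,BGW}.

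\medskip

Even the logarithmic behaviour as $\eps\to0$ has only been partly understood. Let $\msh_t$ be the Cameron--Martin space of $B$ on $[0,t]$, with norm $\|\cdot\|$, and let $\msh=\msh_1$. Let $\Phi_t(h)$ be the solution of \eqref{sde} with $\eps B$ replaced by $h$, and put $\gamma(h)=D\Phi_1(h)D\Phi_1(h)^*$. Following Baudoin, Ouyang and Zhang \cite{BOZ}, set
\[
d^2(y)=\inf_{\Phi_1(h)=y}\frac12\|h\|^2,\qquad d_R^2(y)=\inf_{\Phi_1(h)=y,\ \det\gamma(h)>0}\frac12\|h\|^2 .
\]
The known estimates place the limit points of $\eps^2\log p_1^\eps(x,y)$ between $-d_R^2(y)$ and $-d^2(y)$. They give the limit $-d_R^2(y)$ if $\det\gamma$ is bounded away from zero on the non-degenerate controls that reach $y$. This goes back to \cite{BL} for diffusions, and it is the main theorem of \cite{BOZ} for $H>\frac14$ and $V_0=0$.

With a drift, the two functions really differ. On $\R^2$, take $V_1=\partial_1$, $V_0=(\cos z_1-\cos2z_1)\partial_2$ and $x=y=0$. Then $d(y)=0$. But a non-zero control returning to the origin must reach $|z_1|=2\pi/3$, and $0<d_R(y)<\infty$.

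At a fixed noise level, neither function describes the density (see Example \ref{ex}). The reason is that a control can stay still for free, and the noise cannot. We therefore keep only the controls that fluctuate like the noise, at some scale, around every time.

For a path $w$ and an interval $I=[t_1,t_2]$, define the increment and the rescaled bridge
\[
w(I)=w_{t_2}-w_{t_1},\qquad w^I_\theta=|I|^{-H}\big(w_{t_1+\theta|I|}-w_{t_1}-\theta\, w(I)\big),\quad\theta\in[0,1].
\]
The law of $B^I$ does not depend on $I$. Let $L=20(l+1)$. For $k:[0,1]\to\R^d$, put $k^0_\theta=\theta$ and consider the iterated integrals
\[
S^J_\theta(k)=\int_{0<\theta_1<\dots<\theta_m<\theta}dk^{j_1}_{\theta_1}\cdots dk^{j_m}_{\theta_m},\qquad 0\le m\le L,
\]
with $S^\emptyset=1$. Let $\lambda(k)$ be the smallest eigenvalue of their Gram matrix in $L^2([0,1])$.

\begin{definition}\label{def}
A control $h\in\msh_t$ is $(\kappa,\tau)$-regular if $[0,t]$ has a finite partition into dyadic subintervals $I$ such that
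\[
|I|\le\tau,\qquad |h(I)|\le\kappa^{-1}|I|^{1/4},\qquad \|h^I\|\le\kappa^{-1},\qquad\lambda(h^I)\ge\kappa .
\]
\end{definition}

Here the dyadic subintervals are those obtained from $[0,t]$ by repeated halving. This class of controls depends on the vector fields only through $d$ and $l$. Put
\begin{align*}
D^\eps_t(x,y)&=\inf\big\{\|h\|:\ h\text{ is $(\kappa,\eps\tau)$-regular and }\Phi_t(\eps h)=y\big\}\in(0,\infty],\\
\Lambda_t^\eps(y)&=\det\Big(\sum_{J\in\cA(L)}W_{[J]}(y)W_{[J]}(y)^*\Big)^{1/2},\qquad W_0=tV_0,\quad W_i=\eps t^HV_i .
\end{align*}
We prove two theorems.

\begin{theorem}\label{thA}
There is $\kappa_0>0$ with the following property. For every $\kappa\le\kappa_0$, and every $\tau>0$ small enough in terms of $\kappa$, there are $c,C>0$ such that for all $\eps,t\in(0,1]$ and $x,y\in\R^n$,
\begin{align}
p^\eps_t(x,y)&\ge\frac{c}{\Lambda^\eps_t(y)}\exp\big(-C\,D^\eps_t(x,y)^2\big),\label{lower}\\
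p^\eps_t(x,y)&\le\frac{Ce^{Ct/\eps}}{\Lambda^\eps_t(y)}\exp\big(-c\,D^\eps_t(x,y)^2\big).\label{upper}
\end{align}
In particular, for $\eps=1$ the two bounds differ only in their constants.
\end{theorem}

\begin{theorem}\label{thB}
There is $c>0$ such that for all $x,y\in\R^n$,
\begin{align}
\liminf_{\eps\downarrow0}\eps^2\log p^\eps_1(x,y)&\ge-d_R^2(y),\label{v1}\\
\limsup_{\eps\downarrow0}\eps^2\log p^\eps_1(x,y)&\le-c\,d_R^2(y).\label{v2}
\end{align}
If $H=\frac12$, then for all $x,y\in\R^n$,
\begin{equation}\label{v3}
\lim_{\eps\downarrow0}\eps^2\log p^\eps_1(x,y)=-d_R^2(y).
\end{equation}
\end{theorem}

Inequality \eqref{v1} is of classical type and is included for completeness. To our knowledge the other statements are new. We do not know whether \eqref{v3} holds for $H\neq\frac12$.

The lower bound \eqref{lower} is a chaining argument, as in \cite{KS3,DM,CMP}, but it cannot use the Markov property. The upper bound says that chaining is always optimal. To prove it, we replace almost every path of $B$ by a regular control that has \emph{exactly} the same endpoint and whose Cameron--Martin norm has a Gaussian tail.

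Several ingredients come from earlier work. The reduction to the truncated signature is that of \cite{KS3,GOT}, and the scaling charts are those of \cite{NSW,St}. The use of Borell's inequality to count the intervals of a random partition is inspired by \cite{CLL}. Averaging over finitely many Cameron--Martin directions is standard in the study of positivity, see \cite{BL}. For \eqref{v3} we apply the weighted $L^2$ method of Davies \cite{Da} to the pair formed by the solution and its Malliavin matrix.

Section 2 collects the tools and analyses the equation on one short interval. Theorem \ref{thA} is proved in Section 3, and Theorem \ref{thB} in Section 4.

\section{Preliminary material}

In Sections 2 and 3, constants do not depend on $\eps,t,x,y$ unless this is stated. A constant is called \emph{structural} if it depends only on $H,n,d,l$.

\subsection{Rough paths}
Fix $\frac14<\alpha'<\alpha<\min(H,\frac13)$. Let $\Omega$ be the metric space of geometric $\alpha'$-H\"older rough paths on $[0,1]$ that start at $0\in\R^d$. Let $\|\cdot\|_\alpha$ be the homogeneous $\alpha$-H\"older norm. Let $\cW$ be the space of paths in $W^{\alpha+1/2,2}$ that vanish at $0$. We use the following facts from \cite[Chapters 8, 9, 15]{FV} and \cite{FV2}.
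\begin{itemize}
\item[(R1)] Smooth paths are dense in $\Omega$, and the sets $\{\|\bw\|_\alpha\le K\}$ are compact.
\item[(R2)] The translation $(\bw,k)\mapsto\bw+k$ from $\Omega\times\cW$ to $\Omega$ is uniformly continuous on bounded sets, and $\|\bw+k\|_\alpha\le C(\|\bw\|_\alpha+\|k\|_\cW)$.
\item[(R3)] The dyadic interpolations of $B$ converge to a lift $\bB$, and $\|\bB\|_\alpha$ has a Gaussian tail. The law of $\bB$ charges every non-empty open set, and every set $\{\|\bw\|_\alpha\le\eta\}$ with $\eta>0$. Almost surely, the lift of $B+h$ is $\bB+h$ for all $h\in\msh$.
\end{itemize}
The bridge $\bw^I$ of a rough path is defined by rescaling and translation.

View $S_\theta=(S_\theta^J)_J$ as an element of the tensor algebra over $e_0,\dots,e_d$, truncated at degree $L$. Let $\fg$ be the Lie algebra generated by these letters. Let $\fn$ be the ideal of elements whose $e_0$ coefficient is zero. It is spanned by the brackets $e_{[J]}$, $J\in\cA(L)$, and we give it the Euclidean norm
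\[
|v|^2=\min\Big\{\sum c_J^2:\ v=\sum c_Je_{[J]}\Big\}.
\]
The component of $v$ along $e_1,\dots,e_d$ is written $v^{(1)}$. Define $\ell:\Omega\to\fn$ by $S_1(\bw)=\exp(e_0+\ell(\bw))$. Both $\ell$ and $\lambda$ are continuous on $\Omega$. On a finite-dimensional space of smooth paths, $k\mapsto\ell(\bw+k)$ is a polynomial whose coefficients are continuous in $\bw$.

\begin{lemma}\label{gram}
\begin{enumerate}
\item If $\lambda(\bw)>0$, the derivatives of $\ell$ at $\bw$ in smooth directions span $\fn$.
\item There is a piecewise linear $k$ with $k_0=k_1=0$ and $\lambda(k)>0$. Moreover, $\lambda(\bB^I)>0$ almost surely.
\item If $I'$ is a half of $I$ and $\|\bw^I\|_\alpha\le K$, then $\lambda(\bw^{I'})\le C_K\lambda(\bw^I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $(D_kS_1)S_1^{-1}=\sum_{i\ge1}\int_0^1S_\theta e_iS_\theta^{-1}dk^i_\theta$. It suffices to show that these elements span $\fn$. If a linear form $\mu$ annihilates them, then for all $\theta$ and all $i\ge1$,
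\[
0=\mu(S_\theta e_iS_\theta^{-1})=\sum_JS_\theta^J\,\mu(\ad_{e_{j_1}}\cdots\ad_{e_{j_m}}e_i).
\]
The functions $S^J$ are linearly independent, so $\mu=0$ on $\fn$.

(2) Suppose that a piecewise linear path is given on $[0,\theta]$ with $\theta<1$, and that a linear form $\mu\neq0$ on the truncated tensor algebra vanishes along its signature. The products $S_\theta u_1\cdots u_m$, with $u_j\in e_0+\R^d$ and $m\le L$, span the algebra. Hence one of the polynomials $\mu(S_\theta e^{t_1u_1}\cdots e^{t_mu_m})$ in $t_1,\dots,t_m$ is non-zero. An arbitrarily short prolongation of the path therefore reduces the space of such forms. After finitely many steps we obtain $\lambda>0$.

Subtracting a linear path acts on $S$ by a linear automorphism. So it preserves the condition $\lambda>0$, and we can arrange $k_1=0$. Finally, the Gram determinant of $\bB$ belongs to a finite sum of Wiener chaoses, and it is not the zero variable by (R3). Hence it is almost surely non-zero, and the same follows for $\bB^I$.

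(3) On the relevant half of $[0,1]$, the space-time path of $\bw^I$ is a translate of the image of the space-time path of $\bw^{I'}$ under the linear map $(\theta,w)\mapsto(\theta/2,\,2^{-H}w\pm\theta w^I_{1/2})$. By Chen's identity, $S_{(i+\theta)/2}(\bw^I)=TS_\theta(\bw^{I'})$ for all $\theta$. Here $i\in\{0,1\}$, and $T$ is linear with $\|T^{-1}\|\le C_K$. Now compare the Gram matrices.
\end{proof}

\subsection{The Cameron--Martin space}
For a dyadic interval $I\subset[0,t]$, put $\xi_I(w)=w^I_{1/2}$. We add one more index $*$, with $\xi_*(w)=t^{-H}w_t$. These are the normalized Faber--Schauder coefficients of $w$. The two halves $I_\pm$ of $I$ satisfy
\begin{equation}\label{halves}
w(I_\pm)=\tfrac12w(I)\mp|I|^H\xi_I(w).
\end{equation}

A \emph{tree} is a set $\cS$ of dyadic intervals that contains all ancestors of its elements. A tree with $N-1$ elements determines a partition of $[0,t]$ into $N$ \emph{leaves}, namely the maximal dyadic intervals outside $\cS$. Every finite dyadic partition arises in this way, and at most $4^N$ trees have $N$ leaves. Put
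\[
\Xi_\cS(w)=\sum_{I\in\cS\cup\{*\}}|\xi_I(w)|^2 .
\]
This depends only on the values of $w$ at the endpoints of the leaves.

\begin{lemma}\label{norms}
The map $h\mapsto(\xi_I(h))_I$ is an isomorphism from $\msh_t$ onto the space of square summable families, with bounds independent of $t$. For every finite tree $\cS$,
\begin{gather}
\|h\|^2\asymp\Xi_\cS(h)+\sum_{I\ \mathrm{leaf}}\|h^I\|^2,\label{glue}\\
\Xi_\cS(w)^{1/2}\le C\sum_{I\ \mathrm{leaf}}|I|^{-H}|w(I)|.\label{ramp}
\end{gather}
Moreover, with sums over dyadic intervals,
\begin{equation}\label{carleson}
\sum_I\|h^I\|_\cW^2\le C\|h\|^2,\qquad\sum_{|I|=s}|h(I)|^2\le Cs^{2\alpha}\|h\|^2.
\end{equation}
\end{lemma}

\begin{proof}
For the first claim we may assume $t=1$, by scaling. By the spectral representation of $B$, the space $\msh$ equals $\{h\in W^{H+1/2,2}:h_0=0\}$, with an equivalent norm. For $0<\beta<1$, the Faber--Schauder characterization of $W^{\beta+1/2,2}(0,1)$ \cite[Theorem 3.1]{Tr} states that
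\[
\|h\|^2_{W^{\beta+1/2,2}}\asymp|h_0|^2+|h_1|^2+\sum_I|I|^{2(H-\beta)}|\xi_I(h)|^2 ,
\]
and that all coefficient families with a finite right side occur. Taking $\beta=H$ gives the first claim and \eqref{glue}. Taking $\beta=\alpha$ gives
\[
\|h^I\|_\cW^2\le C\sum_{I'\subset I}(|I'|/|I|)^{2(H-\alpha)}|\xi_{I'}(h)|^2.
\]
Summing over $I$ proves the first half of \eqref{carleson}.

Call $Q(s)$ the second sum in \eqref{carleson}. We have $Q(t)\le t^{2H}\|h\|^2$, and \eqref{halves} gives $Q(s/2)\le\frac12Q(s)+Cs^{2H}\|h\|^2$. The second half follows, since $\alpha<\min(H,\frac12)$.

For \eqref{ramp}, the triangle inequality reduces us to the case where $w(I)\neq0$ for only one leaf $I$. Only $*$ and the ancestors $I'$ of $I$ then contribute, and $|\xi_{I'}(w)|\le|I'|^{-H}|w(I)|$. These bounds form a geometric series.
\end{proof}

The next lemma replaces the independence of increments.

\begin{lemma}\label{decouple}
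There is a structural $q\ge1$ such that, if finitely many events $A_j$ depend on pairwise disjoint sets of the coefficients $\xi_I(B)$, then
\[
\prod_j\PP(A_j)^{q}\le\PP\Big(\bigcap_jA_j\Big)\le\prod_j\PP(A_j)^{1/q}.
\]
\end{lemma}

\begin{proof}
By approximation we may assume that the sets of coefficients are finite. We use \cite[Theorem 1]{CDP}. Let $(Y_j)_j$ be a centered Gaussian vector split into blocks, let $\Sigma$ be its covariance, and let $\Sigma_0$ be the block-diagonal part of $\Sigma$. If $\Sigma\le p\Sigma_0$, then
\[
\EE\prod_j f_j(Y_j)\le\prod_j\big(\EE f_j(Y_j)^p\big)^{1/p}\qquad\text{for all }f_j\ge0 .
\]
If $\Sigma\ge p\Sigma_0$, the reverse inequality holds. By Lemma \ref{norms}, the covariance operator of $(\xi_I(B))_I$ is bounded above and below. Hence $q^{-1}\Sigma_0\le\Sigma\le q\Sigma_0$ for a structural $q$. Take indicator functions for the $f_j$.
\end{proof}

Note that $\bB^I$ depends only on the coefficients $\xi_{I'}(B)$ with $I'\subset I$.

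Write $\langle B,g\rangle$ for the Wiener integral of $g\in\msh_t$. For a finite-dimensional subspace $\cF\subset\msh_t$, let $|B|_\cF$ be the supremum of $\langle B,g\rangle$ over its unit ball. Then $|B|_\cF^2$ is a chi-square variable with $\dim\cF$ degrees of freedom. Integrating the Cameron--Martin formula over a family $(g_u)_{u\in\cU}$ in $\cF$ gives, for $f\ge0$,
\begin{equation}\label{CM}
|\cU|\,\EE f(\bB)=\EE\int_\cU f(\bB+g_u)\,e^{-\langle B,g_u\rangle-\|g_u\|^2/2}\,du .
\end{equation}

\subsection{The equation on a short interval}
A \emph{cell} is a triple $\sigma=(\eps,s,a)\in(0,1]^2\times\R^d$. Its vector fields are
\[
W_0=sV_0+\eps\sum_{i=1}^da^iV_i,\qquad W_i=\eps s^HV_i .
\]
Let $F_\sigma(z,\bw)$ be the value at time $1$ of the solution of $dZ=W_0(Z)d\theta+\sum_iW_i(Z)d\bw^i$ with $Z_0=z$. The \emph{cell of a path $w$ on $I$} is $\sigma=(\eps,|I|,w(I))$. During $I$, the equation driven by $\eps w$ moves $z$ to $F_\sigma(z,w^I)$.

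Identify $\fg$ with the space of Lie polynomials of degree at most $L$. Let $\Gamma v$ be the vector field obtained by substituting $W_j$ for $e_j$ in $v$, and let $\Gamma_zv$ be its value at $z$. By Hypothesis \ref{hyp},
\[
|\zeta|_z=\min\{|v|:\ v\in\fn,\ \Gamma_zv=\zeta\}
\]
is a Riemannian metric on $\R^n$. Its balls are denoted by $U_\sigma(z,\eta)$ and its volume by $m_\sigma$. For $\sigma_0=(\eps,t,0)$ we have $m_{\sigma_0}(dz)=dz/\Lambda^\eps_t(z)$.

We shall also need to track the value of the driving path, up to a small error. For this we use the \emph{augmented} cell. Its state is $(z,b)\in\R^n\times\R^d$, and it has an auxiliary variable $\omega\in\R^d$:
\begin{align*}
\bar F_\sigma(z,b;\bw,\omega)&=\big(F_\sigma(z,\bw),\ b+s^H(w_1+s\omega)\big),\\
\bar\Gamma_{(z,b)}(v,\omega)&=\big(\Gamma_zv,\ s^H(v^{(1)}+s\omega)\big),\qquad (v,\omega)\in\fn\times\R^d.
\end{align*}
Its metric, its balls $\bar U_\sigma$ and its volume $\bar m_\sigma$ are defined from $\bar\Gamma$ in the same way. For $\eta\le1$, it is immediate that
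\begin{equation}\label{proj}
(z',b)\in\bar U_\sigma((z,0),\eta)\quad\Longrightarrow\quad z'\in U_\sigma(z,\eta)\ \text{ and }\ |b|\le Cs^H .
\end{equation}

\begin{lemma}\label{compare}
The metrics of the cells of $w$ on a dyadic interval $I$ and on one of its halves agree up to the factor $(C_0(1+|\xi_I(w)|))^L$, where $C_0$ is structural. The same holds, with $\xi_*(w)$, for $\sigma_0$ and the cell of $w$ on $[0,t]$. Both statements also hold for augmented cells.
\end{lemma}

\begin{proof}
By \eqref{halves}, the fields of the two cells are related by $W_0'=\mu W_0+\sum_i\nu^iW_i$ and $W_i'=\mu^HW_i$. Here $(\mu,\nu)$ equals $(\frac12,\pm\xi_I)$ or $(1,\xi_*)$. So $\Gamma'=\Gamma\Theta$, where $\Theta$ is a graded automorphism of $\fg$ that preserves $\fn$ and satisfies $\|\Theta^{\pm1}\|\le(C_0(1+|\nu|))^L$. Likewise $\bar\Gamma'(v,\omega)=\bar\Gamma(\Theta v,\mu^{1+H}\omega)$.
\end{proof}

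For $\tau\le1$, a cell is called \emph{$\tau$-small} if $s\le\eps\tau$ and $|a|\le s^{1/5}$. Its fields are then $O(s^{1/5})$ in every $C^k$ norm. Consequently, in every $C^k$ norm,
\begin{equation}\label{hom}
[\Gamma v,\Gamma v']=\Gamma[v,v']+O(s^{L/5})\qquad\text{for bounded }v,v'\in\fg .
\end{equation}

\begin{lemma}\label{charts}
The following holds uniformly over $1$-small cells, augmented or not. First,
\begin{equation}\label{euclid}
|\zeta|_z\le Cs^{-2l-1}|\zeta|.
\end{equation}
Second, for every $z$ there is a diffeomorphism $\Psi$ from a fixed Euclidean ball onto a neighbourhood of $z$, with $\Psi(0)=z$, such that the pull-back $\hat\Gamma$ of $\Gamma|_\fn$ (or of $\bar\Gamma$) satisfies $\|\hat\Gamma\|_{C^1}\le C$ and $\hat\Gamma\hat\Gamma^*\ge C^{-1}$. In this chart, the metric and the volume are thus comparable to the Euclidean ones.
\end{lemma}

\begin{proof}
Since $\eps\ge s$, each $V_j$ is a combination of $W_0,\dots,W_d$ with constant coefficients bounded by $s^{-2}$, and $W_0$ occurs only for $j=0$. So for $J\in\cA(l)$ we have $V_{[J]}=\Gamma v_J$, with $v_J\in\fn$ and $|v_J|\le Cs^{-2l}$.

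Put $Q=\sum_{J\in\cA(l)}V_{[J]}V_{[J]}^*$, so that $Q\ge c_0$. Every vector field $Y$ equals $\sum_J\langle Y,Q^{-1}V_{[J]}\rangle V_{[J]}$. Hence $Y(z)=\Gamma_zv(z)$ with $\|v\|_{C^k}\le C_ks^{-2l}\|Y\|_{C^k}$. In the augmented case we then solve for $\omega$, which costs at most one more factor $s^{-1}$. This proves \eqref{euclid}.

Let $Y_i$ be the images of an orthonormal basis under $\Gamma|_\fn$ or $\bar\Gamma$. By \eqref{hom} and the preceding paragraph, $[Y_i,Y_j]=\sum_kc_{ij}^kY_k$, and all $C^m$ norms of the $Y_i$ and the $c_{ij}^k$ are uniformly bounded. For a spanning family with this property, the scaling theorem of Nagel, Stein and Wainger \cite{NSW}, in the form \cite[Theorem 4.1]{St}, provides injective charts as in the statement. Its constants depend only on these norms and on the dimensions.
\end{proof}

Finite-dimensional spaces $E$ of smooth paths carry the norm of $\msh$, and $E_r$ is the ball of radius $r$ in $E$.

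\begin{proposition}\label{local}
Let $\cK\subset\{\lambda>0\}$ be a compact subset of $\Omega$. There is a finite-dimensional space $E$ of smooth paths such that, for every small enough $r>0$, there are $\eta,\tau_1,C>0$ with the following property.

Let $\sigma$ be $\tau_1$-small, let $z\in\R^n$ and $\bw_0\in\cK$, and put $y=F_\sigma(z,\bw_0)$. Let $z'\in U_\sigma(z,\eta)$, and let $\bw$ be within distance $\eta$ of $\bw_0$. Then $k\mapsto F_\sigma(z',\bw+k)$ is a submersion on $E_r$, and its image contains $U_\sigma(y,\eta)$. The image $\nu$ of Lebesgue measure on $E_r$ under this map satisfies
\[
C^{-1}\mathbf 1_{U_\sigma(y,\eta)}\,m_\sigma\le\nu\le C\,m_\sigma .
\]
The same holds for the augmented cell. In that case $z,z'\in\R^{n+d}$, $y=\bar F_\sigma(z;\bw_0,0)$, and the map is $(k,\omega)\mapsto\bar F_\sigma(z';\bw+k,\omega)$ on the ball of radius $r$ of $E\times\R^d$.
\end{proposition}

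\begin{proof}
By Lemma \ref{gram}(1) and compactness, we can choose $E$ so that $D\ell(\bw):E\to\fn$ is onto for all $\bw\in\cK$. All estimates below are uniform for $\bw$ near $\cK$.

\smallskip
\noindent{\it Step 1: the nilpotent model.} For $u\in\fn$ in a bounded set, put $Z=\Gamma(e_0+u)$ and $G(z,u)=e^Z(z)$. Taylor's formula in $\theta$ and \eqref{hom} give, for $\theta\in[0,1]$ and $v\in\fn$,
\[
(e^{\theta Z})_*\Gamma v=\Gamma\big(e^{-\theta\ad(e_0+u)}v\big)+O(s^{L/5}|v|).
\]
By the variational equation of the flow, up to errors $O(s^{L/5}|v|)$,
\begin{equation}\label{dG}
\partial_zG\;\Gamma_zv=\Gamma_G\,e^{-\ad(e_0+u)}v,\qquad\partial_uG\;v=\Gamma_GP(u)v.
\end{equation}
Here $P(u)=\int_0^1e^{-\theta\ad(e_0+u)}d\theta$ is unipotent on $\fn$, hence invertible. By \eqref{euclid}, $G$ is uniformly Lipschitz in $(z,u)$ when $\R^n$ carries the metric of $\sigma$.

\smallskip
\noindent{\it Step 2: comparison with the equation.} Both $F_\sigma(z,\bw)$ and $G(z,\ell(\bw))$ equal
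\[
\sum_{|J|\le L}S_1^J(\bw)\,W_{j_1}\cdots W_{j_m}\mathrm{Id}(z)+O(s^{L/5}).
\]
For the first this is the Euler estimate \cite[Corollary 10.15]{FV}, and for the second it is Taylor's formula. The maps $k\mapsto F_\sigma(z,\bw+k)$ and $k\mapsto G(z,\ell(\bw+k))$ have uniformly bounded second derivatives on $E_2$, see \cite[Chapter 11]{FV}. By interpolation, their first derivatives on $E_1$ differ by $O(s^{L/10})=O(s^{2l+2})$. Thus, writing $F=F_\sigma(z',\bw+k)$,
\begin{equation}\label{dF}
\partial_kF=\Gamma_FA(\bw+k)+O(s^{2l+2}),\qquad A(\bw)=P(\ell(\bw))\,D\ell(\bw).
\end{equation}
The linear map $A(\bw):E\to\fn$ is continuous in $\bw$, independent of $\sigma$, and onto for $\bw\in\cK$. By Step 1 and \eqref{euclid}, the Riemannian distance from $F$ to $y$ is at most
\begin{equation}\label{near}
C\big(\eta+s+|\ell(\bw+k)-\ell(\bw_0)|\big).
\end{equation}

\smallskip
\noindent{\it Step 3: conclusion.} Let $\Psi$ be the chart at $y$. If $r,\eta,\tau_1$ are small, \eqref{near} shows that $f(k)=\Psi^{-1}F_\sigma(z',\bw+k)$ is defined on $E_r$. By \eqref{dF} and \eqref{euclid},
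\[
Df(k)=\hat\Gamma_{f(k)}A(\bw+k)+O(s).
\]
The $n$ singular values of $T=\hat\Gamma_0A(\bw_0)$ lie in a fixed interval $[\beta,\beta^{-1}]$. For small $r$, and then small $\eta$ and $\tau_1$, we have $\|Df-T\|\le\beta/2$ on $E_r$ and $|f(0)|\le\beta r/16$.

Slice $E_r$ by the affine spaces $k'+(\ker T)^\perp$, with $k'\in\ker T$. On each slice $f$ is injective, and its Jacobian is bounded above and below. If $|k'|\le r/8$, then $|f(k')|\le\beta r/8$. By the contraction principle, the image of such a slice contains the open ball of radius $\beta r/4$ about $f(k')$. So it contains the open ball of radius $\beta r/8$ about $0$. For small $\eta$, the latter contains $\Psi^{-1}U_\sigma(y,\eta)$. Fubini's theorem now gives the claims.

\smallskip
In the augmented case, use $\bar G=(G(z,u),\,b+s^H(u^{(1)}+s\omega))$. The new coordinate is linear and creates no error, because $\ell(\bw)^{(1)}=w_1$ and the operators in \eqref{dG} preserve $v^{(1)}$. The three steps then apply with $\fn\times\R^d$, $E\times\R^d$ and $A\oplus\mathrm{Id}$ in place of $\fn$, $E$ and $A$.
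\end{proof}

\section{Density estimates}

\subsection{Lower bound}

\begin{proof}[Proof of \eqref{lower}]
Fix any $\kappa\in(0,1)$. The set
\[
\cK=\{k\in\msh:\ k_1=0,\ \|k\|\le\kappa^{-1},\ \lambda(k)\ge\kappa\}
\]
is compact in $\Omega$, because $\msh$ embeds compactly in $\cW$. Take $E$ and $r,\eta,\tau_1\le1$ from Proposition \ref{local}, and let $\tau\le\min(\tau_1,\kappa^{20})$.

Let $h$ be $(\kappa,\eps\tau)$-regular with $\Phi_t(\eps h)=y$. Let $I_j=[t_{j-1},t_j]$, $1\le j\le N$, be its partition, and let $\cS$ be the corresponding tree. The cells $\sigma_j$ of $h$ on $I_j$ are $\tau_1$-small. Put $z_j=\Phi_{t_j}(\eps h)$. Since $\kappa\le\int_0^1|h^{I_j}_\theta|^2d\theta\le\|h^{I_j}\|^2$, \eqref{glue} gives
\begin{equation}\label{count}
1\le N\le C\|h\|^2 .
\end{equation}

\smallskip
\noindent{\it Step 1: keeping the noise small.} For a small $\eta'>0$, let $\cG_0$ be the event that $|\xi_I(B)|\le\eta'$ for all $I\in\cS\cup\{*\}$ and $\|\bB^{I_j}\|_\alpha\le\eta'$ for all $j$. These $2N$ conditions involve disjoint sets of coefficients. By (R2), (R3) and Lemma \ref{decouple}, $\PP(\cG_0)\ge e^{-CN}$.

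On $\cG_0$, iterating \eqref{halves} gives $|B(I_j)|\le C\eta'|I_j|^H$, because $H<1$. Let $\bw_j$ be the translate of $\bB^{I_j}$ by the path $\theta\mapsto h^{I_j}_\theta+\theta|I_j|^{-H}B(I_j)$. By (R2) we can fix $\eta'$ so that, on $\cG_0$, each $\bw_j$ is within $\eta$ of $h^{I_j}$.

\smallskip
\noindent{\it Step 2: steering.} Let $u=((k_1,\omega_1),\dots,(k_{N-1},\omega_{N-1}),k_N)$ range over the product $\cU$ of the balls of radius $r$, and put $\omega_N=0$. Define $g_u\in\msh_t$ by
\[
(g_u)_{t_{j-1}+\theta|I_j|}-(g_u)_{t_{j-1}}=|I_j|^H\,k_j(\theta).
\]
Let $z_j'$ be the value at time $t_j$ of the solution driven by $\eps(B+h+g_u)$, and let
\[
b_j=(B+g_u)_{t_j}+\sum_{i\le j}|I_i|^{1+H}\omega_i .
\]
Then $(z_0',b_0)=(z_0,0)$ and $(z_j',b_j)=\bar F_{\sigma_j}(z'_{j-1},b_{j-1};\bw_j+k_j,\omega_j)$.

Fix a Borel set $A\subset U_{\sigma_N}(y,\eta)$. Call $u$ \emph{successful} if $z_N'\in A$ and
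\[
(z_j',b_j)\in O_j:=\bar U_{\sigma_j}((z_j,0),\eta)\cap\bar U_{\sigma_{j+1}}((z_j,0),\eta),\qquad 1\le j<N.
\]
We integrate first in $k_N$, using \eqref{proj} and Proposition \ref{local}. We then integrate in the other variables in decreasing order, using the augmented version. On $\cG_0$, the set of successful $u$ therefore has measure at least
\[
C^{-N}m_{\sigma_N}(A)\prod_{j<N}\bar m_{\sigma_j}(O_j).
\]

Put $\sigma_{N+1}=\sigma_0$. Let $M_j\ge1$ be the comparison factor between $\sigma_j$ and $\sigma_{j+1}$ obtained by applying Lemma \ref{compare} along the tree. The tour through $I_1,\dots,I_N$ and back to the root crosses each edge at most twice. Hence, by \eqref{glue} and \eqref{count},
\[
\prod_{j\le N}M_j\le\prod_{I\in\cS\cup\{*\}}\big(C_0(1+|\xi_I(h)|)\big)^{4L}\le e^{C\|h\|^2}.
\]
Now $O_j\supset\bar U_{\sigma_j}((z_j,0),\eta/M_j)$, so $\bar m_{\sigma_j}(O_j)\ge cM_j^{-n-d}$ by Lemma \ref{charts}. Also $m_{\sigma_N}\ge M_N^{-n}m_{\sigma_0}$. On $\cG_0$, the successful $u$ thus have measure at least $e^{-C\|h\|^2}m_{\sigma_0}(A)$.

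\smallskip
\noindent{\it Step 3: the cost of steering.} Work on $\cG_0$, and let $u$ be successful. Then $|b_j|\le C|I|^H$ for each leaf $I$ adjacent to $t_j$. For $j<N$ this follows from \eqref{proj}, and for $j=N$ from the recursion. The endpoints and the midpoint of any $I'\in\cS$ are adjacent to leaves contained in $I'$. So a path $b$ that takes the values $b_j$ at the times $t_j$ has $\Xi_\cS(b)\le CN$. By \eqref{ramp},
\[
\Xi_\cS(g_u)^{1/2}\le\Xi_\cS(b)^{1/2}+\Xi_\cS(B)^{1/2}+C\sum_j|I_j|\le C\sqrt N .
\]
Thus $\|g_u\|^2\le CN$, by \eqref{glue}.

All the paths $h+g_u$ lie in a deterministic space $\cF$ of dimension at most $CN$. For $C'$ large, the event $\cG=\cG_0\cap\{|B|^2_\cF\le C'N\}$ has probability at least $\frac12\PP(\cG_0)$. Apply \eqref{CM} to the shifts $h+g_u$, and keep only the event $\cG$ and the successful $u$. The exponential factor is then at least $e^{-C\|h\|^2}$. Since $|\cU|\le C^N$, we obtain
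\[
\PP(X^\eps_t\in A)\ge e^{-C\|h\|^2}m_{\sigma_0}(A).
\]
Let $A$ shrink to $y$, and optimize over $h$.
\end{proof}

\subsection{Upper bound}
Given $K$ and $\kappa_1>0$, consider the compact set
\[
\cK=\{\bw\in\Omega:\ w_1=0,\ \|\bw\|_\alpha\le K,\ \lambda(\bw)\ge\kappa_1\}.
\]
For a rough path $\bw$ on $[0,t]$, call a dyadic interval $I$ \emph{good} if
\[
|I|\le\eps\tau,\qquad|w(I)|\le|I|^{1/4},\qquad\bw^I\in\cK .
\]
Let $\cT(\bw)$ be the tree of those dyadic intervals that are not contained in a good one. If it is finite, its leaves are good.

Let $\cS$ be a tree with $N$ leaves. Let $\cE_\cS$ be the event that every leaf $I$ other than the last one satisfies at least one of the following conditions, where $\hat I$ is the parent of $I$:
\begin{itemize}
\item[(a)] $|\hat I|>\eps\tau$;
\item[(b)] $|\hat I|\le\tau$ and $|B(\hat I)|>\frac12|\hat I|^{1/4}$;
\item[(c)] $\|\bB^{\hat I}\|_\alpha>\sqrt K$;
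\item[(d)] $\lambda(\bB^I)\le C_K\kappa_1$, with $C_K$ from Lemma \ref{gram}(3).
\end{itemize}

\begin{lemma}\label{tree}
For every $\delta\in(0,1)$ there are $K$ and $\kappa_1$ such that the following holds for all small $\tau$, and for every tree $\cS$ with $N$ leaves.
\begin{enumerate}
\item Let $g\in\msh_t$ vanish before the last leaf, with $\|g\|\le1$. If $\cS\subset\cT(\bB+g)$, then $\cE_\cS$ occurs.
\item $\PP(\cE_\cS)\le3\cdot2^N\delta^{(N-1-2t/(\eps\tau))/6}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $I$ be a leaf other than the last one, and suppose that (a) fails. The parent $\hat I$ is not good for $\bB+g$, so there are three cases. If its increment is too large, then (b) holds for small $\tau$, because $|g(\hat I)|\le|\hat I|^H$. If $\|(\bB+g)^{\hat I}\|_\alpha>K$, then (c) holds for large $K$, by (R2) and \eqref{carleson}. In the remaining case, Lemma \ref{gram}(3) gives (d), since $(\bB+g)^I=\bB^I$.

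(2) At most $2t/(\eps\tau)$ leaves satisfy (a). Let $j=\lceil(N-1-2t/(\eps\tau))/6\rceil$, which we may assume to be positive. On $\cE_\cS$ there are $j$ distinct parents satisfying (b), or $j$ distinct parents satisfying (c), or $j$ leaves satisfying (d). There are at most $3\cdot2^N$ choices. So it suffices to bound the probability by $\delta^j$ for each fixed family $\mathcal I$ of $j$ intervals.

For (b) and (c) we use Borell's inequality in the following form. Suppose that $f(\bB+h)\le a_1f(\bB)+a_2\|h\|$ for all $h\in\msh_t$, and that $\EE f^2\le a_3^2j$. Then
\[
\PP\Big(f>\big(2a_1a_3+a_2\sqrt{2\log(1/\delta)}\big)\sqrt j\Big)\le\delta^j .
\]

For (c), take $f^2=\sum_{I\in\mathcal I}\|\bB^I\|_\alpha^2$. By (R2), (R3) and \eqref{carleson}, the constants $a_1,a_2,a_3$ are structural. So a large $K$ works.

For (b), take $f^2=\sum_{I\in\mathcal I}|I|^{-1/2}|B(I)|^2$, where all $I\in\mathcal I$ have length at most $\tau$. Here $a_1=1$ and $a_3\le C\tau^{H-1/4}$, and \eqref{carleson} gives $a_2\le C\tau^{\alpha-1/4}$. So every small $\tau$ works.

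For (d), distinct leaves involve disjoint sets of coefficients. Lemma \ref{decouple} bounds the probability by $\PP(\lambda(\bB^I)\le C_K\kappa_1)^{j/q}$. By Lemma \ref{gram}(2), a small $\kappa_1$ works once $K$ is fixed.
\end{proof}

We next turn a rough path into a regular control.

\begin{lemma}\label{replace}
Given $K$ and $\kappa_1$, there are $\kappa_0,C_2>0$ such that the following holds for all small $\tau$ and all $\kappa\le\kappa_0$. For every tree $\cS$ with $N$ leaves there is $\varrho_\cS>0$, which may depend on $t$, such that
\[
D_t^\eps(x,y)^2\le C_2\big(N+\Xi_\cS(w)\big)
\]
whenever $\cT(\bw)=\cS$ and the solution driven by $\eps\bw$ ends within Euclidean distance $\varrho_\cS$ of $y$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{local} to $\cK$. By continuity, we may choose $r,\eta,\tau_1\le1$ so small that $\lambda(\bw'+k+k')\ge\kappa_1/2$ whenever $\bw'$ is within $\eta$ of $\cK$, $k\in E_r$, and $k'$ is linear with slope at most $\tau_1$. By (R1), there is a finite set $\mathcal N$ of smooth paths such that every element of $\cK$ is within $\eta$ of one of them. Let $\tau\le\tau_1$.

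Let $I_1,\dots,I_N$ be the leaves of $\cS$, and let $\sigma_j$ be the cell of $w$ on $I_j$. These cells are $\tau_1$-small. Let $z_0,\dots,z_N$ be the positions of the solution at the endpoints of the leaves. Put $y_j=z_j$ for $j<N$, and $y_N=y$. By \eqref{euclid}, $(y_N,0)\in\bar U_{\sigma_N}((z_N,0),\eta)$ if $\varrho_\cS$ is small enough.

For each $j$, choose an element of $\mathcal N$ within $\eta$ of $\bw^{I_j}$. The augmented part of Proposition \ref{local} corrects it, by an element of $E_r$, to a smooth path $k_j$ such that
\[
F_{\sigma_j}(z_{j-1},k_j)=y_j,\qquad k_j(1)=-|I_j|\,\omega_j,\qquad|\omega_j|\le1 .
\]
Define $h$ on $I_j=[t_{j-1},t_j]$ by
\[
h_{t_{j-1}+\theta|I_j|}-h_{t_{j-1}}=\theta\,w(I_j)+|I_j|^Hk_j(\theta).
\]
Then $\Phi_t(\eps h)=y$ and $|h(I_j)-w(I_j)|\le|I_j|^{1+H}$. The bridges $h^{I_j}_\theta=k_j(\theta)-\theta k_j(1)$ are uniformly bounded in $\msh$, and they satisfy $\lambda\ge\kappa_1/2$. So $h$ is $(\kappa_0,\eps\tau)$-regular, for some $\kappa_0$ that does not depend on $\tau$. Finally, \eqref{ramp} gives $\Xi_\cS(h-w)\le C$, and \eqref{glue} gives the bound on $\|h\|^2$.
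\end{proof}

\begin{proof}[Proof of \eqref{upper}]
We first fix the constants. The variable $\Xi_\cS(B)$ is the squared norm of a Gaussian vector of dimension $dN$ with bounded covariance. So there is a structural $\beta>0$ such that $\EE e^{16\beta\Xi_\cS(B)}\le2^N$. By Lemma \ref{compare}, there is a structural $C_1\ge1$ such that the cell $\sigma$ of any path $w$ on a leaf of $\cS$ satisfies
\begin{equation}\label{volumes}
m_\sigma\le\prod_{I\in\cS\cup\{*\}}\big(C_0(1+|\xi_I(w)|)\big)^{nL}m_{\sigma_0}\le C_1^Ne^{\beta\Xi_\cS(w)}m_{\sigma_0}.
\end{equation}
Put $C_3=2e^\beta C_1$, and choose $\delta$ with $8C_3\delta^{1/12}\le\frac12$. Take $K,\kappa_1$ from Lemma \ref{tree}, and $\kappa_0$ from Lemma \ref{replace}. Take $E,r$ from Proposition \ref{local} applied to $\cK$, and let $\tau$ be small.

An infinite tree has subtrees of every finite size. Lemma \ref{tree} with $g=0$ therefore shows that $\cT(\bB)$ is almost surely finite.

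Fix a tree $\cS$ with $N$ leaves and last leaf $I=[t',t]$. Let $A$ be the Euclidean ball of radius $\varrho$ about $y$. For $k\in E$, let $g_k$ vanish on $[0,t']$ and equal $|I|^Hk(\theta)$ at time $t'+\theta|I|$. By \eqref{glue} and \eqref{ramp}, we may assume $r$ so small that $\|g_k\|\le1$ on $E_r$. Let $\cF=\{g_k:k\in E\}$. Let $\mathcal Z$ be the random set of those $k\in E_{r/2}$ for which $\cT(\bB+g_k)=\cS$ and the solution driven by $\eps(\bB+g_k)$ ends in $A$. By \eqref{CM},
\begin{equation}\label{avg}
\PP\big(\cT(\bB)=\cS,\ X_t^\eps\in A\big)\le C\,\EE\big[e^{|B|_\cF}\,|\mathcal Z|\big].
\end{equation}

Suppose that $\mathcal Z$ contains a point $k_0$, and put $\bw=\bB+g_{k_0}$. Then $\cE_\cS$ occurs, and $\Xi_\cS(w)\le2\Xi_\cS(B)+C$. The interval $I$ is good for $\bw$; let $\sigma$ be its cell. The solution driven by $\eps(\bB+g_k)$ ends at $F_\sigma(X^\eps_{t'},\bw^I+k-k_0)$, and $\mathcal Z\subset k_0+E_r$. By Proposition \ref{local} and \eqref{volumes},
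\[
|\mathcal Z|\le Cm_\sigma(A)\le C\,C_1^Ne^{2\beta\Xi_\cS(B)}\,\mathbf 1_{\cE_\cS}\,m_{\sigma_0}(A).
\]
Write $D=D_t^\eps(x,y)$. If $\varrho\le\varrho_\cS$, Lemma \ref{replace} shows in addition that $D<\infty$ and
\[
1\le Ce^{\beta N+2\beta\Xi_\cS(B)}e^{-\beta D^2/C_2}.
\]

Insert these bounds in \eqref{avg}, and use H\"older's inequality with exponents $2,4,4$. This gives
\[
\frac{\PP(\cT(\bB)=\cS,\ X_t^\eps\in A)}{m_{\sigma_0}(A)}\le C\,C_3^N\,\PP(\cE_\cS)^{1/2}\big(e^{-\beta D^2/C_2}+\mathbf 1_{\{\varrho>\varrho_\cS\}}\big).
\]
By Lemma \ref{tree}(2) and the choice of $\delta$, we have $\sum_\cS C_3^N\PP(\cE_\cS)^{1/2}\le Ce^{Ct/\eps}$. Sum over $\cS$ and let $\varrho\downarrow0$. The left side tends to $\Lambda^\eps_t(y)p_t^\eps(x,y)$, and dominated convergence on the right yields \eqref{upper}. Theorem \ref{thA} is proved.
\end{proof}

\subsection{Two applications}
For Gaussian kernels, changing the diffusion constant only changes the constant in the exponent. This remains true under Hypothesis \ref{hyp}, although the laws of $\eps B$ and $\eps'B$ are mutually singular.

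\begin{corollary}
For fixed $\eps,\eps'\in(0,1]$ there are $c,C>0$ such that
\[
\Lambda^1_t(y)\,p_t^\eps(x,y)\le C\big(\Lambda_t^1(y)\,p_t^{\eps'}(x,y)\big)^c,\qquad t\in(0,1],\quad x,y\in\R^n.
\]
\end{corollary}

\begin{proof}
Let $\mu=\eps/\eps'$ and $\kappa'=\kappa_0\min(\mu,\mu^{-1})^{2L}$. If $h$ is $(\kappa_0,\eps\tau)$-regular, then $\mu h$ is $(\kappa',\eps'\mu\tau)$-regular, and $\Phi_t(\eps'\mu h)=\Phi_t(\eps h)$. For small $\tau$, combine \eqref{upper} for $\eps$ with \eqref{lower} for $\eps'$. The functions $\Lambda_t^\eps$, $\Lambda_t^{\eps'}$ and $\Lambda_t^1$ are comparable.
\end{proof}

\begin{example}\label{ex}
On $\R^2$, take $V_1=\partial_1$ and $V_0=(1-\cos z_1)\partial_2$. Let $\eps=t=1$, $x=0$ and $y=(0,\delta)$, with $\delta\downarrow0$. Small multiples of one fixed non-zero bridge give $d_R^2(y)=O(\delta)$. We claim that $D^2\asymp\delta^{-1/(2H)}$, so that
\[
\log p_1^1\big(0,(0,\delta)\big)\asymp-\delta^{-1/(2H)} .
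\]

Indeed, for small $\tau$ a regular $h$ oscillates by at most $1$ on each of its $N$ intervals $I$. So, for a suitable integer $j$,
\[
\int_I(1-\cos h)\ge c\int_I|h-2\pi j|^2\ge c\kappa|I|^{1+2H}.
\]
By convexity $\delta\ge cN^{-2H}$, and \eqref{count} gives the lower bound on $D$.

Conversely, take $k$ from Lemma \ref{gram}(2). Concatenate $N=2^j$ time-rescaled copies of $\mu N^{-H}k$, with $\mu\in[1,3]$. For small $\kappa$ and large $N$ this control is regular, and $\|h\|^2\le CN$. Moreover, $\int(1-\cos h)\sim\frac12\mu^2N^{-2H}\int k^2$, so these controls reach every small $\delta$.
\end{example}

\section{Varadhan estimates}

In this section $t=1$, the points $x,y$ are fixed, and $p_\eps=p^\eps_1(x,\cdot)$.

\subsection{General Hurst parameter}

\begin{proof}[Proof of \eqref{v1}]
Let $\Phi_1(h)=y$ and $\det\gamma(h)>0$. Let $E\subset\msh$ be an $n$-dimensional space on which $D\Phi_1(h)$ is invertible, and let $\cF=E+\R h$. Fix a small $r>0$.

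If $\eta$ is small and $\eps\|\bB\|_\alpha\le\eta$, the map $k\mapsto\Phi_1(\eps\bB+h+k)$ on $E_r$ is $C^1$-close to $k\mapsto\Phi_1(h+k)$. So it has bounded Jacobian, and its image contains a fixed neighbourhood of $y$. Applying \eqref{CM} to the shifts $(h+k)/\eps$, we get
\[
p_\eps(y)\ge c\exp\Big(-\frac{(\|h\|+r)^2}{2\eps^2}-\frac{\|h\|+r}{\eps}\Big)\,\PP\big(\eps\|\bB\|_\alpha\le\eta,\ |B|_\cF\le1\big).
\]
Let $\eps\downarrow0$, then $r\downarrow0$, and optimize over $h$.
\end{proof}

\begin{proof}[Proof of \eqref{v2}]
Let $h$ be $(\kappa,\eps\tau)$-regular. Proposition \ref{local}, applied to its last interval, shows that $D\Phi_1(\eps h)$ is onto. Hence $\eps^2D^\eps_1(x,y)^2\ge2d_R^2(y)$. Since $\Lambda_1^\eps(y)\ge c\eps^{nl}$, the claim follows from \eqref{upper}.
\end{proof}

\subsection{Brownian case}
Let $H=\frac12$, and write $h^0_t=t$. Then $\gamma(h)$ is the value at time $1$ of the solution of
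\[
d\gamma_t=\sum_{i=1}^d(V_iV_i^*)(\Phi_t)\,dt+\sum_{j=0}^d\big(DV_j(\Phi_t)\gamma_t+\gamma_tDV_j(\Phi_t)^*\big)dh^j_t,\qquad\gamma_0=0.
\]
Thus $Z=(\Phi,\gamma)$ solves an autonomous equation in $\R^m$, with $m=n+n(n+1)/2$, started at $z_0=(x,0)$. We write $Z_t(z,\bw)$ for its solution started at $z$ and driven by $\bw$. The Malliavin matrix of $X_1^\eps$ is $\eps^2\gamma(\eps\bB)$.

Kusuoka and Stroock \cite[Theorem 2.17 and Corollary 3.25]{KS2} bound the moments of the inverse Malliavin matrix, and the derivatives of the density. Their bounds are negative powers of the constant in Hypothesis \ref{hyp}, multiplied by constants that depend only on upper bounds for the fields. For the fields $(V_0,\eps V_1,\dots,\eps V_d)$, that constant is at least $c_0\eps^{2l}$. Hence for every integer $q$ there are $C_q,N_q$ such that
\begin{equation}\label{KS}
\EE\,\|\gamma(\eps\bB)^{-1}\|^{q}+\|p_\eps\|_{C^q}\le C_q\eps^{-N_q}.
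\end{equation}

The large deviation principle cannot separate degenerate controls from non-degenerate ones, because it does not distinguish a set from its closure. The next lemma works at an exponentially small resolution instead.

\begin{lemma}\label{micro}
Let $0<M<d_R^2(y)$ and $\vartheta\in(0,1)$. There is $C$ such that, for all small $r>0$ and all $\eps\in(0,1]$,
\[
\PP\big(|X_1^\eps-y|\le r,\ \gamma(\eps\bB)\ge\sqrt r\,\mathrm{Id}\big)\le Cr^{-m/2}e^{-\vartheta M/\eps^2}.
\]
\end{lemma}

\begin{proof}
Choose $R$ such that $\PP(\eps\|\bB\|_\alpha>R)\le Ce^{-M/\eps^2}$, and such that $\|h\|_\alpha\le R$ whenever $\frac12\|h\|^2\le M$. For $\|\bw\|_\alpha\le R$ and $|z-z_0|\le1$, the solution $Z(z,\bw)$ stays in a fixed ball $\mathcal O$, and it is $C_R$-Lipschitz in $z$. We modify the vector fields of $Z$ outside $\mathcal O$, and obtain smooth compactly supported fields $Y_0,\dots,Y_d$. Put
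\[
A=\{(x',\gamma')\in\mathcal O:\ |x'-y|\le r,\ \gamma'\ge\sqrt r\,\mathrm{Id}\}.
\]
It suffices to bound $\pi=\PP(Z_1(z_0,\eps\bB)\in A,\ \eps\|\bB\|_\alpha\le R)$, and we may assume $A\neq\emptyset$.

\smallskip
\noindent{\it Step 1: cheap controls stay away from $A$.} We claim that, for small $r$,
\begin{equation}\label{away}
\operatorname{dist}(Z_1(z,h),A)\ge(C_R+2)r\quad\text{if }|z-z_0|\le r\text{ and }\tfrac12\|h\|^2\le M .
\end{equation}
Otherwise $|\Phi_1(h)-y|\le Cr$, and the singular values of $D\Phi_1(h)$ are at least $r^{1/4}/2$. The second derivative of $\Phi_1$ is bounded on bounded subsets of $\msh$. So $\|D\Phi_1-D\Phi_1(h)\|\le r^{1/4}/4$ on the ball of radius $\sqrt r$ about $h$.

On that ball $\Phi_1$ is therefore a submersion. By the contraction principle, its image contains the ball of radius $r^{3/4}/4$ about $\Phi_1(h)$, and hence contains $y$. This gives $d_R^2(y)\le\frac12(\sqrt{2M}+\sqrt r)^2$, which is false for small $r$.

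\smallskip
\noindent{\it Step 2: the weight.} Take a smooth $f:\R^m\to[0,1]$ that equals $1$ within distance $C_Rr$ of $A$ and is supported within distance $(C_R+1)r$ of $A$. Put
\begin{align*}
\phi(z)&=M\min\big(1,\operatorname{dist}(z,\operatorname{supp}f)/r\big),\\
\psi(t,z)&=\inf_h\Big\{\frac12\int_0^{1-t}|\dot h_s|^2ds+\phi(Z_{1-t}(z,h))\Big\}.
\end{align*}
Then $0\le\psi\le M$, and $\psi(1,\cdot)=0$ on the support of $f$. By \eqref{away}, $\psi(0,z)=M$ for $|z-z_0|\le r$.

Only controls of energy at most $M$ matter in the infimum, so $\psi$ is Lipschitz in $z$. The dynamic programming principle reads
\[
\psi(t,z)=\inf_h\Big\{\frac12\int_0^\theta|\dot h_s|^2ds+\psi(t+\theta,Z_\theta(z,h))\Big\}.
\]
Together with the bound $|Z_\theta(z,h)-z|\le C\int_0^\theta(1+|\dot h_s|)ds$, it shows that $\psi$ is also Lipschitz in $t$. At a point where $\psi$ is differentiable, test this principle with the constant control $\dot h^i=-Y_i\psi$. We find
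\begin{equation}\label{HJ}
\partial_t\psi+Y_0\psi\ge\frac12\sum_{i=1}^d(Y_i\psi)^2\qquad\text{a.e.}
\end{equation}

\smallskip
\noindent{\it Step 3: the $L^2$ estimate.} The function $u(t,z)=\EE f(Z_{1-t}(z,\eps\bB))$ is smooth and compactly supported. It solves $\partial_tu+Y_0u+\frac{\eps^2}2\sum_iY_i^2u=0$. Put $\varphi=\vartheta\psi/\eps^2$ and $Q(t)=\int u^2e^{2\varphi}dz$. Integration by parts gives
\begin{align*}
\int e^{2\varphi}u\,Y_0u&=-\int e^{2\varphi}u^2\big(Y_0\varphi+\tfrac12\dv Y_0\big),\\
\int e^{2\varphi}u\,Y_i^2u&=-\int e^{2\varphi}\big[(Y_iu)^2+u\,Y_iu\,(2Y_i\varphi+\dv Y_i)\big]\\
&\le\int e^{2\varphi}u^2\big(Y_i\varphi+\tfrac12\dv Y_i\big)^2 .
\end{align*}
Using $(a+b)^2\le a^2/\vartheta+b^2/(1-\vartheta)$ and then \eqref{HJ}, we get
\[
-\frac12Q'\le\int e^{2\varphi}u^2\Big[\frac{\vartheta}{\eps^2}\Big(\frac12\sum_i(Y_i\psi)^2-Y_0\psi-\partial_t\psi\Big)+C\Big]\le CQ .
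\]
The constant $C$ depends neither on $r$ nor on $\eps$. Hence $Q(0)\le CQ(1)=C\int f^2\le C$.

For $|z-z_0|\le r$ we have $u(0,z)\ge\pi$ and $\psi(0,z)=M$. Therefore $r^m\pi^2e^{2\vartheta M/\eps^2}\le C$, as required.
\end{proof}

\begin{proof}[Proof of \eqref{v3}]
By \eqref{v1}, only the upper bound remains. If $d_R(y)=0$, it follows from \eqref{KS}. Otherwise, let $M$ and $\vartheta$ be as in Lemma \ref{micro}. By that lemma, \eqref{KS} and Markov's inequality,
\[
\PP(|X_1^\eps-y|\le r)\le Cr^{-m/2}e^{-\vartheta M/\eps^2}+C_qr^{q/2}\eps^{-N_q}.
\]
Choose a bounded kernel on the unit ball with integral $1$ and with vanishing moments of orders $1,\dots,q-1$. Integrate $p_\eps$ against it at scale $r$ around $y$. Taylor's formula gives
\[
p_\eps(y)\le C_q\big(r^{-n}\,\PP(|X_1^\eps-y|\le r)+r^q\|p_\eps\|_{C^q}\big).
\]
Fix $\eta>0$, take $r=e^{-\eta/\eps^2}$, and choose $q$ with $(q/2-n)\eta\ge M$. Then
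\[
\limsup_{\eps\downarrow0}\eps^2\log p_\eps(y)\le-\vartheta M+(n+m/2)\eta .
\]
Letting $\eta\downarrow0$, $\vartheta\uparrow1$ and $M\uparrow d_R^2(y)$ completes the proof of Theorem \ref{thB}.
\end{proof}

\end{document}
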